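# The homotopy type of spaces of symplectic embeddings between four-dimensional toric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the weak homotopy type of the space of symplectic embeddings of a concave toric domain into any open convex toric domain containing it. This includes all nested pairs of four-dimensional ellipsoids. The answer is $T^2$, $U(2)$, or $S^1\times(S^3\vee S^{2m-1}\vee S^{2m})$ for an explicit $m$. In particular we answer a question of Munteanu. For convex sources we strengthen Munteanu's noncontractibility theorem, and show that the new criterion is sharp for every polydisk target.

## 1. Introduction

Let $\omega_0$ be the standard form on $\mathbb C^2$, and let $\mu_0(z)=(\pi|z_1|^2,\pi|z_2|^2)$. We consider toric domains
$$X=\mu_0^{-1}(\Omega),\qquad \Omega=\{0\le x_1\le a,\ 0\le x_2\le f(x_1)\},$$
where $f$ is continuous, nonincreasing and positive on $[0,a)$. The *intercepts* of $X$ are $a$ and $b=f(0)$. Put
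$$s=\max_\Omega\,(x_1+x_2).$$
The domain is *convex* if $f$ is concave. It is *concave* if $f$ is convex and $f(a)=0$. The ellipsoid $E(a,b)$ is both.

Throughout, $Y$ is the **interior** of a convex toric domain with intercepts $c,d$. The space $\operatorname{Emb}(X,Y)$ consists of the maps $X\to Y$ that extend to symplectic embeddings of a neighborhood of $X$, with the $C^\infty$ topology.

If $X\subset Y$, the diagonal unitary matrices give a map $\iota:T^2\to\operatorname{Emb}(X,Y)$. Up to homotopy, *Munteanu's loop* is
$$\Lambda(t)=\operatorname{diag}(t,t^{-1})|_X,\qquad t\in S^1.$$

### Previous results

* Munteanu [Mu, Theorem 1.8] proved that $\Lambda$ is noncontractible if $X$ is convex, $a<c<b<d$, and $c_1^{\rm ECH}(\overline Y)<c_2^{\rm ECH}(X)$. Since $c_2^{\rm ECH}(X)=\min(2a,s,2b)$, the last condition amounts to $c<2a$. He observed that $\Lambda$ is contractible if a round ball fits between the domains. He asked what happens for ellipsoids with $2a<c<b<d$ [Mu, Question 1.5].
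* Chaidez and Munteanu [CM] proved, for suitable ellipsoids in every dimension, that the torus of rotations is injective on mod 2 homology. In dimension four their hypothesis is $a<c<b<d<2a$.
* McDuff [Mc2] and Cristofaro-Gardiner [CG] proved connectedness for ellipsoids, and for concave sources with convex targets.
* Full homotopy types are known in several cases where the source is a ball or a union of balls. Hind, Pinsonnault and Wu [HPW] obtained $U(2)$ for a ball in a ball. For closed rational targets see [LP, ALP].

### New results

For concave $X$, the set $\Omega^+=\mathbb R^2_{\ge0}\setminus\Omega$ is convex. For $j_1,j_2\in\{1,2,\dots,\infty\}$ put
$$A(j_1,j_2)=\inf_{q\in\Omega^+}(j_1q_1+j_2q_2),\qquad\text{with }\infty\cdot0=0 .$$

**Theorem A.** *Let $X\subset Y$ be concave, and order the coordinates so that $c\le d$. Let $m=\sup\{j\in\mathbb N: A(j,1)<c\}$. There is a weak homotopy equivalence*
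$$\operatorname{Emb}(X,Y)\simeq\begin{cases}T^2,&m=1,\\ S^1\times(S^3\vee S^{2m-1}\vee S^{2m}),&2\le m<\infty,\\ U(2),&m=\infty.\end{cases}$$
*If $m=1$, then $\iota$ is itself a weak equivalence. If $m\ge2$, then $\Lambda$ is contractible.*

For $X=E(a,b)$ we have $A(j,1)=\min(ja,b)$. Thus $m=\infty$ if $b<c$, and $m=\lceil c/a\rceil-1$ otherwise. This has three consequences for ellipsoids.

1. In Munteanu's range, the rotations account for the entire weak homotopy type.
2. His question has a positive answer: **the loop is contractible when $2a<c<b<d$.**
3. In that range a higher-dimensional obstruction remains. The group $\pi_{2m-1}$ contains a class of infinite order that dies in $\operatorname{Emb}(X,\mathbb C^2)\simeq U(2)$.

Theorem A follows from a statement that does not require $X\subset Y$. Let $G$ be the group of germs of biholomorphisms of $(\mathbb C^2,0)$. For a smooth complex curve germ $\Gamma$ at $0$, put $A(\Gamma)=A(j_1,j_2)$, where $j_l$ is the vanishing order of the $l$-th coordinate on $\Gamma$.

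**Theorem A′.** *If $X$ is concave and $\max(a,b)<d$, then $\operatorname{Emb}(X,Y)$ is weakly equivalent to*
$$G_{<c}=\{\gamma\in G: A(\gamma(\mathbb C\times0))<c\}.$$

For convex sources we prove the following.

**Theorem B.** *Let $X\subset Y$ be convex. Consider the condition*
$$c\le\min(2a,s)\quad\text{or}\quad d\le\min(2b,s).\tag{$*$}$$

1. *If $(*)$ holds, then $\iota$ is injective on $\pi_1$ and on homology with arbitrary coefficients. In particular $\Lambda$ has infinite order.*
2. *If $Y$ is an open polydisk and $(*)$ fails, then $\Lambda$ is contractible.*

Part 1 replaces Munteanu's hypothesis $c<\min(2a,b)$ by $c\le\min(2a,s)$. For example, for the polydisk $P(1,1)$ inside $\operatorname{int}P(c,d)$, the loop is noncontractible exactly when $\min(c,d)\le2$. The earlier results apply to none of these pairs.

The papers [Mu, CM] use closed targets. Contractibility in $Y$ implies contractibility in $\overline Y$, and under a strict inequality in $(*)$ we may enlarge $Y$ slightly. So Theorem B contains Munteanu's main theorem and the four-dimensional case of [CM]. We do not claim that $(*)$ is necessary for an arbitrary convex pair.

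### Method

One pseudoholomorphic plane of area at most $c$ passes through the center of an embedding, as in Gromov's nonsqueezing argument. For concave sources we show that its germ there is the only obstruction, even in families.

Comparing spaces of almost complex structures by tame inflation goes back to McDuff [Mc1]; see also [LP]. Constructing embeddings by modifying Kähler forms or potentials follows [MP, WN, EV]; see also [Ev]. Detecting a loop by a phase carried by a holomorphic curve is Munteanu's idea.

## 2. Preliminaries

**Families.** Some of our spaces consist of germs, or of tensors that are standard outside a compact set. We use them only through families over finite polyhedra. A family must be $C^\infty_{\rm loc}$-continuous, with one domain for all the germs and one compact set for all the tensors. Homotopy groups and weak equivalences are defined by such families.

The Cayley transform identifies the complex structures tamed by a symplectic form with a convex set. Hence tame almost complex structures prescribed near a closed set can be extended, also in families and equivariantly, and the extensions form a contractible space.

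**Potentials.** We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $u_l=\log|z_l|^2$, $\theta_l=\arg z_l$ and $u_l^+=\max(u_l,0)$. The same notation is used for coordinates $w$ on the source. The closed ball of radius $r$ is $B_r$, and "invariant" means $T^2$-invariant.

An invariant Kähler form $\sigma$ on $\mathbb C^2$ equals $dd^c\psi$, where $\psi$ is invariant, convex in $u$ and nondecreasing in each $u_l$. Its moment map $\mu_\sigma=(\mu_1,\mu_2)=\nabla_u\psi$ depends linearly on $\sigma$, and
$$d^c\psi=\tfrac1{2\pi}(\mu_1\,d\theta_1+\mu_2\,d\theta_2).\tag{1}$$

We use the regularized maximum $\operatorname{rmax}$ [De, Lemma I.5.18]. It is smooth, convex, nondecreasing in each entry, and within $1$ of the maximum. Its partial derivatives sum to $1$. An entry that is at least $2$ below another entry can be omitted. It preserves plurisubharmonicity and strict plurisubharmonicity.

The first lemma is a standard fact of toric Kähler geometry [Ab].

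**Lemma 1.** *Let $\sigma$ be an invariant Kähler form, and let $\kappa$ be smooth and convex on an open convex set $O\subset\mathbb R^2$. Then*
$$\Phi_\kappa(w)=\big(w_l\exp(\tfrac12\partial_l\kappa(\mu_\sigma(w)))\big)_{l=1,2}$$
*is a local diffeomorphism on $\mu_\sigma^{-1}(O)$, and $\Phi_\kappa^*i$ is compatible with $\sigma$.*

*Proof.* Off the axes use the coordinates $(x,\theta)$, with $x=\mu_\sigma$. The complex structure with holomorphic coordinates $u_l/2+i\theta_l$ is compatible with $\sigma$ exactly when $\partial u/\partial x$ is symmetric and positive definite. The map $\Phi_\kappa$ adds $\operatorname{Hess}\kappa$ to this matrix.

On an axis $d\Phi_\kappa$ is block diagonal. Its normal block is a positive scalar, and its tangential block is invertible by the same computation in one variable. Compatibility extends to the axes by continuity. ∎

**Lemma 2.** *There is an invariant Kähler form $\omega_Y=dd^c\Psi$ on $\mathbb C^2$ and a symplectomorphism $(Y,\omega_0)\to(\mathbb C^2,\omega_Y)$ preserving angles and moment maps. For each $q\in\mu_0(Y)$,*
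$$q_1u_1^++q_2u_2^+-O(1)\ \le\ \Psi\ \le\ c\,u_1^++d\,u_2^++O(1).\tag{2}$$

*Proof.* Take a smooth convex exhaustion function $\kappa$ on the open convex set $\{x:(|x_1|,|x_2|)\in\mu_0(Y)\}$, and apply Lemma 1 to $\omega_0$. The map $\Phi_\kappa:Y\to\mathbb C^2$ is proper, because
$$\pi|\Phi_\kappa|^2=\sum x_le^{\partial_l\kappa}\ge\langle x,\nabla\kappa\rangle\ge\kappa(x)-\kappa(0).$$
Hence it is a diffeomorphism. Put $\omega_Y=(\Phi_\kappa)_*\omega_0$.

The upper bound follows from $0\le\mu_1<c$ and $0\le\mu_2<d$. The lower bound follows from convexity and monotonicity of $\Psi$, since $q$, $(q_1,0)$, $(0,q_2)$ and $0$ are all values of the moment map. ∎

We identify $Y$ with $(\mathbb C^2,\omega_Y)$. Let $\mathcal J$ be the contractible space of $\omega_Y$-tame almost complex structures equal to $i$ outside a compact set. For $J\in\mathcal J$, let $\mathcal S(J)$ be the convex set of closed forms that tame $J$ and equal $\omega_Y$ outside a compact set.

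Each $J\in\mathcal J$ extends to $\mathbb{CP}^1\times\mathbb{CP}^1$. We use the following theorem of Gromov and McDuff; see [Gr] and [MS, §9.4].

> Suppose a closed connected four-manifold, with $J$ tamed by a symplectic form, contains an embedded $J$-sphere of square zero whose class has minimal positive area. Then the $J$-spheres in this class are embedded and foliate the manifold. The leaf through a point depends continuously on the point and on $J$.

**Lemma 3.** *For $J\in\mathcal J$ and $p\in\mathbb C^2$ there is a unique $J$-sphere through $p$ in the class $[\mathbb{CP}^1\times\mathrm{pt}]$, and it depends continuously on $(J,p)$. Its affine part $L=L(J,p)$ is a properly embedded plane. For large $|z_1|$ it is a graph*
$$z_2=e+\ell(z_1),\qquad e\in\mathbb C,\quad \ell\text{ holomorphic},\quad \ell=O(1/|z_1|),\tag{3}$$
*and the rest of $L$ is bounded. Moreover $\int_L\omega\le c$ for all $\omega\in\mathcal S(J)$.*

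*Proof.* For $N>\max(c,d)$ and large $C$, the form
$$dd^c\operatorname{rmax}\big(\Psi,\ N\log(1+|z_1|^2)+N\log(1+|z_2|^2)-C\big)$$
extends to $\mathbb{CP}^1\times\mathbb{CP}^1$, tames $J$, and gives the two factors equal area. So the quoted theorem applies to $\{z_2=\infty\}$. The leaf through $p$ misses that sphere. By positivity of intersections it meets $\{z_1=\infty\}$ once, transversally. This gives (3).

The form $\omega-\omega_Y$ has a compactly supported primitive. So $\int_L\omega$ is the limit, as $R\to\infty$, of the integrals of $d^c\Psi$ over $L\cap\{|z_1|=R\}$. The first term in (1) contributes at most $c$. If $e\ne0$, the contribution of the second tends to zero. If $e=0$ and $\ell\not\equiv0$, then $d\theta_2<0$ on these circles for large $R$. If $e=0$ and $\ell\equiv0$, the second term is absent. ∎

## 3. Embeddings as Kähler charts

In §§3–5, $X$ is concave.

Let $\mathcal K$ be the set of invariant Kähler forms on $\mathbb C^2$ with proper moment map. It is convex. For $\sigma\in\mathcal K$ the functions $\mu_l/|w_l|^2$ are smooth and positive, so
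$$w\mapsto\Big(w_l\sqrt{\mu_l(w)/(\pi|w_l|^2)}\Big)_{l=1,2}$$
is a proper symplectic map $(\mathbb C^2,\sigma)\to(\mathbb C^2,\omega_0)$. It is therefore a diffeomorphism. Call its inverse $h_\sigma$, and put $X_\sigma=h_\sigma(X)=\mu_\sigma^{-1}(\Omega)$.

Let $\mathcal P$ be the space of quadruples $(J,\omega,\sigma,g)$, where $J\in\mathcal J$, $\omega\in\mathcal S(J)$, $\sigma\in\mathcal K$, and $g$ is a germ along $X_\sigma$ of an embedding into $\mathbb C^2$ with
$$g^*J=i,\qquad g^*\omega=\sigma .$$
In a family, the maps $g\circ h_\sigma$ are required to have a common domain.

**Lemma 4.** *$\mathcal P$ is weakly equivalent to $\operatorname{Emb}(X,Y)$.*

*Proof.* The forms $\omega_t=(1-t)\omega_Y+t\omega$ all tame $J$. The compactly supported Poincaré lemma supplies a primitive of $\omega-\omega_Y$ depending linearly on this form. Moser's method then gives a compactly supported isotopy $\Theta_t$ with $\Theta_t^*\omega_t=\omega_Y$. The structure $\Theta_t^*J$ is tamed by both $\omega_Y$ and $\Theta_t^*\omega$. Hence
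$$(\Theta_t^*J,\ \Theta_t^*\omega,\ \sigma,\ \Theta_t^{-1}\circ g)$$
is a deformation retraction of $\mathcal P$ onto $\mathcal P_0=\{\omega=\omega_Y\}$.

A point of $\mathcal P_0$ consists of a germ $\varphi=g\circ h_\sigma$ of a symplectic embedding along $X$, an arbitrary $\sigma\in\mathcal K$, and an extension $J\in\mathcal J$ of $g_*i$. The last two choices are contractible, also in families. So forgetting them is a weak equivalence.

Finally, restricting germs to $X$ is a weak equivalence. Indeed, in the original coordinates on $Y$, a compact family in $\operatorname{Emb}(X,Y)$ can be deformed by
$$\varphi\mapsto t^{-1}\varphi(t\,\cdot),\qquad 1-\varepsilon\le t\le1.\tag{4}$$
For $t<1$ these maps are canonically defined on the neighborhood $t^{-1}X$ of $X$. The same formula deforms families of germs. ∎

The next lemma moves all of $X_\sigma$ close to the origin without changing $J$ or $g$.

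**Lemma 5.** *For each family in $\mathcal P$ there are $\lambda>1$ and a deformation $(J,\omega_T,\sigma_T,g)$, $T\ge0$, in $\mathcal P$ with the following properties. The identity $g^*\omega_T=\sigma_T$ holds on a fixed neighborhood of $0$, and $\mu_{\sigma_T}^{-1}(\lambda\Omega)$ shrinks uniformly to $0$ as $T\to\infty$.*

*Proof.* Choose $\lambda>1$ so that every $g$ is a holomorphic and symplectic embedding on $\mu_\sigma^{-1}(\lambda^3\Omega)$.

The set $\lambda^2\Omega^+$ is convex and stable under addition of nonnegative vectors, and its closure misses $\lambda\Omega$. So for each point of $\lambda\Omega$ there is an affine function with two negative slopes that is positive at the point and negative on $\lambda^2\Omega^+$. By compactness, choose finitely many such functions $\ell_\nu$, at least one of which is positive at each point of $\lambda\Omega$.

Let $\vartheta$ be smooth and convex, zero on $(-\infty,0]$, with $\vartheta'>0$ on $(0,\infty)$. Then $\kappa=\sum\vartheta\circ\ell_\nu$ is convex, vanishes on $\lambda^2\Omega^+$, and satisfies $\partial_1\kappa,\partial_2\kappa<0$ on $\lambda\Omega$.

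By Lemma 1, $\Phi_{T\kappa}$ is a local diffeomorphism. It is the identity outside $\mu_\sigma^{-1}(\lambda^2\Omega)$, so it is a diffeomorphism of $\mathbb C^2$. Put
$$\sigma_T=(\Phi_{T\kappa})_*\sigma\in\mathcal K,\qquad \omega_T=\omega+g_*(\sigma_T-\sigma)\in\mathcal S(J).$$
Then $\mu_{\sigma_T}^{-1}(\lambda\Omega)=\Phi_{T\kappa}(\mu_\sigma^{-1}(\lambda\Omega))$, which shrinks to $0$. ∎

Let $\mathcal G$ be the space of pairs $(J,g)$, where $J\in\mathcal J$ and $g$ is a germ at $0$ of an embedding into $\mathbb C^2$ with $g^*J=i$. Such a pair determines a smooth complex curve germ
$$\Gamma(J,g)=g^{-1}\big(L(J,g(0))\big).$$
Let $\mathcal G_{<c}\subset\mathcal G$ be defined by $A(\Gamma(J,g))<c$.

**Lemma 6.** *The forgetful map $\mathcal P\to\mathcal G$ takes values in $\mathcal G_{<c}$.*

*Proof.* Take $\lambda$ from Lemma 5. Let $\zeta$ be a holomorphic coordinate on $\Gamma$ centered at $0$, and let $j_1,j_2$ be the vanishing orders of $w_1,w_2$. On the boundary of a sufficiently small disk $D=\{|\zeta|\le\varepsilon\}$ we have $d\theta_l\ge\lambda^{-1/2}j_l\,d\arg\zeta$ whenever $j_l<\infty$. If $j_l=\infty$, the $l$-th moment coordinate vanishes on $\Gamma$.

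For large $T$ we have $\mu_{\sigma_T}(\partial D)\subset\lambda\Omega^+$. By Lemma 3 and (1),
$$c\ \ge\ \int_L\omega_T\ \ge\ \int_D\sigma_T\ \ge\ \lambda^{1/2}A(\Gamma).$$
Hence $A(\Gamma)<c$. ∎

## 4. Inflation along one plane

The converse of Lemma 6 is the main step.

Call $(\omega,\sigma)\in\mathcal S(J)\times\mathcal K$ *$r$-adapted* to $(J,g)$ if $g^*\omega=\sigma$ on $B_r$ and $\mu_\sigma(w)\in\Omega^+$ for $|w|\ge r$. Here $B_r$ lies in the domain of a holomorphic representative of $g$. An adapted pair gives a point of $\mathcal P$. Since $\Omega^+$ is convex, **the $r$-adapted pairs form a convex set.**

**Proposition 7.** *Assume $\max(a,b)<d$. Every $(J,g)\in\mathcal G_{<c}$ has an $r$-adapted pair for all sufficiently small $r$.*

*Proof.* Put $p=g(0)$ and $L=L(J,p)$. Use $w=g^{-1}$ as holomorphic coordinates near $p$, and let $j_l$ be the vanishing order of $w_l|_L$ at $p$. Choose $q\in\Omega^+$ and numbers $\beta,c',d'$ with
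$$\alpha:=j_1q_1+j_2q_2<c'<c,\qquad \max(a,b)<\beta<d'<d .$$
Terms with $q_l=0$ are omitted from all sums. In particular this applies when $j_l=\infty$. Fix $\delta>0$ with
$$\max(\alpha/c',\beta/d')+\delta/c'<1-\delta.\tag{5}$$
We first build a taming form on $\mathbb C^2\setminus\{p\}$ whose potential has a logarithmic pole at $p$. We then correct it at infinity and at $p$.

*Step 1: a background form.* Near $p$ write $\omega_Y=dd^cH+d\upsilon$. Here $H(w)$ is the positive Hermitian form given by the $(1,1)$-part of $\omega_Y(p)$, and
$$\upsilon=O(|w|),\qquad d\upsilon(v,iv)=O(|w|)\,|v|^2 .$$
Multiply $\upsilon$ by a cutoff that vanishes near $p$, equals $1$ outside a tiny ball, and has differential at most $\varepsilon/|w|$. For small $\varepsilon$ this gives a form $\omega'\in\mathcal S(J)$ equal to $dd^cH$ near $p$.

*Step 2: data near $L$.* Choose a small closed coordinate ball $B$ about $p$ such that:

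* $\omega'=dd^cH$ near $B$;
* $L\cap B$ is a disk, cut out transversally by a holomorphic function defined near $B$;
* each $w_l$ with $q_l\ne0$ vanishes on this disk only at $p$.

Choose $V=\{|z_1|\ge R_0\}$, disjoint from $B$, such that $J=i$ and (3) hold near $V$. The rest of $L$ is an annulus. Let $N$ be a thin compact neighborhood of its closure, and put $U=B\cup N\cup V$.

There is a smooth function $\eta:U\to\mathbb C$ that cuts out $L$ transversally, is holomorphic on $B$, equals $z_2-e-\ell(z_1)$ on $V$, and has $J$-linear differential at every point of $L$. Indeed, the two given defining functions trivialize the complex conormal bundle of the sphere $\overline L$ over two disjoint disks. This bundle has degree zero, so the trivializations extend over the annulus. Realize the extension as the differential of a function vanishing on $L$, patch by a partition of unity, and shrink $N$. Since $\bar\partial_J\eta$ vanishes along $L$,
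$$|\bar\partial_J\eta|\le C|\eta|\quad\text{on }N.\tag{6}$$

Define a function $\varrho$ and a closed real one-form $\vartheta$ by
$$(\varrho,\vartheta)=\Big(\sum q_l\log|w_l|^2,\ \sum q_l\,d\arg w_l\Big)\ \text{ on }B,$$
$$(\varrho,\vartheta)=(\alpha\log|z_1|^2,\ \alpha\,d\arg z_1)\ \text{ on }V.$$
They are smooth near the two boundary circles of the annulus, and $\vartheta$ has period $2\pi\alpha$ on both circles. So both extend smoothly over $N$, with $\vartheta$ closed.

For a large $R$, chosen below, we redefine $\eta$ on $\{|z_1|\ge R\}$ as
$$\eta=z_2-e-\chi(|z_1|/R)\,\ell(z_1).$$
Here $\chi$ is a fixed cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On the shell $\Sigma=\{R\le|z_1|\le2R\}$ we have
$$|\bar\partial\eta(v)|\le C\,|dz_1(v)|/|z_1|^2,\tag{7}$$
with $C$ independent of $R$.

*Step 3: the inflation form.* For large $T$ choose a smooth convex function $F$ with $F(t)=t$ for $t\ge-T$, constant for $t\le-3T$, and with $F''\le1/T$. Put
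$$W=\beta\log|\eta|^2-\varrho,\qquad \xi=\beta\frac{d\eta}{\eta}-\tfrac12d\varrho-i\vartheta,\qquad \Xi=F''(W)\,\frac{i}{2\pi}\,\xi\wedge\bar\xi .$$
The functions $\eta$ and $e^\varrho$ have no common zero except $p$, so $\Xi$ is smooth on $U\setminus\{p\}$. It is closed, because $d\xi=0$ and $dW=\xi+\bar\xi$.

The function $W$ is bounded below on $\partial U$. Hence for large $T$ the form $\Xi$ vanishes near $\partial U$. We extend it by zero to $\mathbb C^2\setminus\{p\}$.

Decomposing $\xi$ with respect to $J$ gives
$$\Xi(v,Jv)=\frac{F''(W)}{\pi}\big(|\xi^{1,0}(v)|^2-|\xi^{0,1}(v)|^2\big).$$
We estimate this in three regions. The constant $C'$ is independent of $T$ and $R$.

* On $B$ and on $V\setminus\Sigma$ we have $\xi^{0,1}=0$, so $\Xi(v,Jv)\ge0$.
* On $N$ the form $\xi^{0,1}$ is bounded, by (6). So $\Xi(v,Jv)\ge-C'|v|^2/T$.
* If $\alpha\log R^2\ge3T$, then $|\eta|\ge1$ on $\Sigma\cap\operatorname{supp}\Xi$. By (7), $\Xi(v,Jv)\ge-C'|dz_1(v)|^2/(T|z_1|^4)$ on $\Sigma$.

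Let $P(z_1)=\operatorname{rmax}(\log(1+|z_1|^2),C_0)$, with $C_0$ so large that $P$ is constant outside $V$. The form $dd^cP$ is nonnegative on $J$-complex lines, and for large $|z_1|$ it is the Fubini–Study form in $z_1$. Choose first $T$ and then $R$ large. The three estimates show that
$$\omega_1=\delta\,\omega'+\delta\,dd^cP+\Xi$$
tames $J$ on $\mathbb C^2\setminus\{p\}$.

*Step 4: correction at infinity.* Outside a compact set, $\omega_1=dd^c\phi_\infty$, where
$$\phi_\infty=\delta\Psi+\delta P+\alpha u_1+F\big(\beta\log|z_2-e|^2-\alpha u_1\big).$$
For $|z_1|\ge2R$ this follows from the definition of $\Xi$. For $|z_1|\le2R$ and large $|z_2|$, the form $\Xi$ vanishes and the last two terms add up to the pluriharmonic function $\beta\log|z_2-e|^2$.

We have
$$\phi_\infty\le\delta\Psi+\delta u_1^++\max(\alpha u_1^+,\beta u_2^+)+O(1).$$
By (2), $\Psi\ge\max(c'u_1^+,d'u_2^+)-O(1)$. So (5) gives $\Psi-\phi_\infty\to+\infty$ at infinity.

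Outside a large sphere replace $\phi_\infty$ by $\operatorname{rmax}(\phi_\infty,\Psi-C)$, with $C$ so large that nothing changes near the sphere. The new form tames $J$ and equals $\omega_Y$ outside a compact set.

*Step 5: correction at $p$.* Now let $u_l=\log|w_l|^2$. On $B\setminus\{p\}$ we have $\omega_1=dd^c\phi_0$ for the smooth function $\phi_0=\delta H+\varrho+F(W)$. Since $\eta=O(|w|)$,
$$\phi_0\le\max(\langle q,u\rangle,\beta u_1,\beta u_2)+O(1).$$
Choose $\lambda<1$ so that $\lambda q$, $(\lambda\beta,0)$ and $(0,\lambda\beta)$ lie in $\Omega^+$. Put
$$\psi_S=\lambda\operatorname{rmax}(\langle q,u\rangle,\beta u_1,\beta u_2,-S)+\pi|w|^2 .$$
Let $\psi_*\le\psi_S$ be the same expression without the entry $-S$. Then $\psi_S$ is smooth on $\mathbb C^2$, the form $dd^c\psi_S$ lies in $\mathcal K$, and $\psi_*-\phi_0\to+\infty$ as $w\to0$.

Choose $C$ so that $\psi_*-C<\phi_0-2$ near $\partial B$. For all small $r$ we have $\psi_*-C>\phi_0+2$ on $B_r\setminus\{0\}$. Given such an $r$, choose $S$ so large that $\psi_S=\psi_*$ for $|w|\ge r/2$.

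Replace $\phi_0$ by $\operatorname{rmax}(\phi_0,\psi_S-C)$. This equals $\phi_0$ near $\partial B$ and $\psi_S-C$ on $B_r$. We obtain a smooth form $\omega\in\mathcal S(J)$ with $g^*\omega=\sigma:=dd^c\psi_S$ on $B_r$.

For $|w|\ge r$, the value $\mu_\sigma(w)$ is a convex combination of $\lambda q$, $(\lambda\beta,0)$ and $(0,\lambda\beta)$, plus a nonnegative vector. So it lies in $\Omega^+$, and $(\omega,\sigma)$ is $r$-adapted. ∎

## 5. Proofs of Theorems A′ and A

**Proposition 8.** *If $\max(a,b)<d$, then $\mathcal P\to\mathcal G_{<c}$ is a weak equivalence.*

*Proof.* Let $(J_k,g_k)$, $k\in D^n$, be a family in $\mathcal G_{<c}$ with a lift to $\mathcal P$ over $\partial D^n$. It suffices to find a lift over $D^n$ whose boundary values are homotopic, through lifts, to the given ones.

Fix $k_0$. Proposition 7 gives an $r$-adapted pair $(\omega,\sigma)$ at $k_0$, with $B_r$ inside the common domain of the $g_k$. For $k$ near $k_0$, choose a continuous family of compactly supported diffeomorphisms $f_k$ with $f_{k_0}=\mathrm{id}$ and $f_k\circ g_{k_0}=g_k$ on $B_r$. Tameness is an open condition, so $((f_k)_*\omega,\sigma)$ is $r$-adapted for $k$ near $k_0$.

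Cover $D^n$ by the interiors of finitely many compact neighborhoods carrying such lifts. By Lemma 5, these lifts and the boundary lift can be deformed through lifts until all are $r$-adapted for one common $r$. Adapted pairs form a convex set. Hence a partition of unity gives a lift over $D^n$, and linear interpolation joins its boundary values to the deformed boundary lift. ∎

Embed $G$ in $\mathcal G$ by $\gamma\mapsto(i,\gamma^{-1})$. Since $L(i,0)=\mathbb C\times0$, we have $G\cap\mathcal G_{<c}=G_{<c}$.

**Proposition 9.** *The inclusion $G_{<c}\subset\mathcal G_{<c}$ is a weak equivalence.*

*Proof.* We first treat $G\subset\mathcal G$. Let $\mathcal F$ be the space of pairs $(p,M)$, where $M:\mathbb C^2\to T_p\mathbb C^2$ is a real isomorphism and $\omega_Y(p)$ tames $M_*i$.

A point of $\mathcal G$ is an arbitrary smooth germ $g$ with one-jet in $\mathcal F$, together with an extension $J\in\mathcal J$ of $g_*i$. Germs with a given one-jet form a convex set, and the extensions are contractible. So $\mathcal G\to\mathcal F$ is a weak equivalence.

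The space $\mathcal F$ is a principal $GL_2(\mathbb C)$-bundle over the contractible space of pairs $(p,M_*i)$. The group $G$ maps by a weak equivalence to one fiber. Hence $G\subset\mathcal G$ is a weak equivalence.

Now take a family $(D^n,\partial D^n)\to(\mathcal G_{<c},G_{<c})$. By the above there is a homotopy $(J_{k,t},g_{k,t})$ in the pair $(\mathcal G,G)$ that ends in $G$. Let $\Gamma_{k,t}$ be the corresponding curve germs.

There is a family $\gamma_{k,t}\in G$ with $\gamma_{k,0}=\mathrm{id}$ and $\gamma_{k,t}(\Gamma_{k,0})=\Gamma_{k,t}$. To construct it, subdivide the time interval finely. On a subinterval starting at $t_0$, each $\Gamma_{k,t}$ is the graph of a holomorphic germ $f_{k,t}$ from $T_0\Gamma_{k,t_0}$ to its orthogonal complement. Use the shears
$$(v,v')\mapsto\big(v,\ v'+f_{k,t}(v)-f_{k,t_0}(v)\big),$$
and compose over successive subintervals.

The homotopy $(J_{k,t},g_{k,t}\circ\gamma_{k,t})$ has curve germ $\Gamma_{k,0}$ at all times, so it stays in $\mathcal G_{<c}$. It lies in $G$ whenever the original homotopy does. Thus all relative homotopy sets of $(\mathcal G_{<c},G_{<c})$ are trivial. ∎

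Lemma 4 and Propositions 8 and 9 prove **Theorem A′**.

**Proof of Theorem A.** We have $a<c\le d$ and $b<d$, so Theorem A′ applies. Write
$$\gamma(\zeta,0)=(x_1\zeta+x_2\zeta^2+\cdots,\ y\zeta+\cdots),$$
and let $j_1,j_2$ be the orders of the two components. If $j_1=1$, then $A(j_1,j_2)\le a<c$. If $j_1>1$, then $j_2=1$. So for finite $m$ we have $G_{<c}=G^{(m)}:=\{j_1\le m\}$.

Consider the map
$$G\to\mathbb C^*\times\{(x,y)\in\mathbb C^m\times\mathbb C:(x_1,y)\ne0\},\qquad \gamma\mapsto(\det d\gamma(0);\,x_1,\dots,x_m,y).$$
It has a continuous section. Its fibers are convex, since the determinant is linear in the second column. Therefore $G^{(m)}\simeq\mathbb C^*\times Z_m$, where
$$Z_m=\{(x,y):x\ne0,\ (x_1,y)\ne0\}.$$

For $m=1$ we have $Z_1=\mathbb C^*\times\mathbb C$, which gives $T^2$.

For $2\le m<\infty$, cover $Z_m$ by the two open sets
$$\{x_1\ne0\}\simeq S^1,\qquad \{(x_2,\dots,x_m)\ne0,\ y\ne0\}\simeq S^{2m-3}\times S^1 .$$
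Their intersection is equivalent to the product of these two spaces, and the inclusions are equivalent to the projections. So $Z_m$ is equivalent to the join:
$$Z_m\simeq S^1*(S^{2m-3}\times S^1)\simeq\Sigma^2(S^{2m-3}\times S^1)\simeq S^3\vee S^{2m-1}\vee S^{2m}.$$

For $m=\infty$, the space $G_{<c}$ is either $G$ or the increasing union of the open sets $G^{(n)}$. In the finite-dimensional models above, passing from $G$ to $G^{(n)}$ removes a closed submanifold of real codimension $2n$. In both cases, therefore, $G_{<c}\simeq G\simeq U(2)$.

It remains to follow $\iota$ through these equivalences. For large $C$, the form $\sigma=dd^c\operatorname{rmax}(\Psi,|z|^2-C)$ lies in $\mathcal K$ and equals $\omega_Y$ near $X_\sigma$. The family $(i,\omega_Y,\sigma,t)$, $t\in T^2$, lifts $\iota$ to $\mathcal P_0$. Its image in $G_{<c}$ is $\gamma=t^{-1}$, for which
$$\det d\gamma(0)=(t_1t_2)^{-1},\qquad x_1=t_1^{-1}.$$
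For $m=1$ this is a homotopy equivalence. For $m\ge2$ the determinant induces an isomorphism on $\pi_1$, and it is constant along $\Lambda$. ∎

## 6. Convex sources: proof of Theorem B(1)

We use two theorems of Bishop [Bi]; see also [Ch].

* A sequence of complex curves with locally bounded area has a subsequence converging to an effective holomorphic cycle, both as currents and locally in the Hausdorff sense.
* A closed complex curve in $\mathbb C^2$ with finite area in $\mathbb{CP}^1\times\mathbb{CP}^1$ has analytic closure there, and so is algebraic.

**Lemma 10.** *Let $(\mathbb C^2,\sigma=dd^c\psi)$ be the model, given by Lemma 2, of the interior of a convex toric domain with parameters $a',s'$. Suppose $c<\min(2a',s')$. There is $R>2$ such that every smooth complex curve $\Gamma\ni0$ that is closed in $\operatorname{int}B_R$ and has $\int_\Gamma\sigma\le c$ satisfies one of the following:*

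*(i) $\operatorname{dist}(\Gamma,(0,1))<1/3$;*

*(ii) $\operatorname{dist}(\Gamma,(0,1))>2/3$, and $dw_1\ne0$ on $T_0\Gamma$.*

*Proof.* Otherwise there are counterexamples $\Gamma_n\subset\operatorname{int}B_n$ with $n\to\infty$. A subsequence converges to an effective cycle $D$ in $\mathbb C^2$ that passes through $0$ and has $\int_D\sigma\le c$.

Let $q$ be a value of $\mu_\sigma$ with positive coordinates, and put $\phi=\sum q_l\log(1+|w_l|^2)$. Applying (2) to a slightly larger multiple of $q$ shows that $\psi-\phi\to\infty$ at infinity. For large $C$, the function $\operatorname{rmax}(\phi,\psi-C)$ equals $\phi$ on any given compact set, and it equals $\psi-C$ near infinity. Stokes' theorem therefore gives $\int_Ddd^c\phi\le c$.

So $D$ is algebraic. If $n_l$ is the degree of $w_l$ on $D$, then $n_1q_1+n_2q_2\le c$ for all such $q$. Since $c<s'$, we get $n_1n_2=0$. Since $c<2a'$, we get $n_1\le1$.

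If $n_1=0$, then $D$ is a union of vertical lines and contains $\{w_1=0\}$. Then (i) holds for large $n$.

Otherwise $D$ is the line $\{w_2=0\}$ with multiplicity one. For large $n$, the part of $\Gamma_n$ in the unit bidisk is then a branched cover of the $w_1$-disk of degree one, hence a graph. Then (ii) holds. Both cases contradict the choice of $\Gamma_n$. ∎

*Proof of Theorem B(1).* By symmetry assume $c\le\min(2a,s)$. Let $K\supset T^2$ be a connected finite polyhedron, and let $\varphi_k$, $k\in K$, be a family extending $\iota$. We show that $K$ retracts onto $T^2$. This suffices, since any null-homotopy or null-homology is carried by such a $K$.

The rescaling (4) fixes $\iota$. So we may assume that all $\varphi_k$ are defined on the interior of a slightly larger multiple of $X$, whose parameters satisfy $c<\min(2a',s')$. By Lemma 2 we may regard them as symplectic embeddings
$$g_k:(\mathbb C^2,\sigma)\to(\mathbb C^2,\omega_Y).$$
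For $t\in T^2$ we have $g_t=g_1\circ t$, and $g_1$ is equivariant.

Take $R$ from Lemma 10. Choose a family $J_k\in\mathcal J$ with $g_k^*J_k=i$ on $B_R$, equal to a single invariant structure $J_*$ for $k\in T^2$. By Lemma 3, the curves
$$\Gamma_k=g_k^{-1}\big(L(J_k,g_k(0))\big)\cap\operatorname{int}B_R$$
satisfy the hypotheses of Lemma 10.

The axis $\{z_2=0\}$ is the fixed set of a circle action preserving $J_*$, so it equals $L(J_*,0)$. Thus (ii) holds for $k\in T^2$. The distance from $\Gamma_k$ to $(0,1)$ is continuous in $k$, and $K$ is connected. Hence (ii) holds for all $k$.

The line bundle with fibers $T_pL(J,p)$ over the contractible space $\mathcal J\times\mathbb C^2$ has a nowhere zero section $v(J,p)$. By (ii), the formula
$$k\mapsto dw_1\big(dg_k(0)^{-1}\,v(J_k,g_k(0))\big)$$
defines a map $K\to\mathbb C^*$. On $T^2$ it is a constant multiple of $t_1^{-1}$.

The determinant of the unitary part of $d\varphi_k(0)\in Sp(4,\mathbb R)$ defines a second map $K\to S^1$, equal to $t_1t_2$ on $T^2$. Together these two maps give a retraction $K\to T^2$. ∎

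## 7. Sharpness: proof of Theorem B(2)

Let $Y$ be an open polydisk, with $c\le d$ by symmetry, and suppose $(*)$ fails. If $c>s$, a round ball fits between $X$ and $Y$, and $\Lambda$ contracts in $SU(2)$.

Otherwise $c>2a$. We also have $d>s$. Indeed, the only alternative is $d>2b$, and together with $d\ge c>2a$ this gives $d>a+b\ge s$.

We construct a path $\varphi_\tau\in\operatorname{Emb}(X,Y)$, $0\le\tau\le1$, such that $\varphi_0$ is $T^2$-equivariant and
$$\varphi_1\circ\operatorname{diag}(t^2,t)=\operatorname{diag}(t,t^2)\circ\varphi_1\qquad(t\in S^1).\tag{8}$$
The embedding $\varphi_1$ is an equivariant analogue of the symplectic folding of Lalonde and McDuff.

Such a path suffices. The loops
$$t\mapsto\operatorname{diag}(t,t^2)^{-1}\circ\varphi_\tau\circ\operatorname{diag}(t^2,t)$$
join $t\mapsto\operatorname{diag}(t,t^{-1})\circ\varphi_0$ to a constant loop. The equivariant embedding $\varphi_0$ preserves $\mu_0$. So the maps $r^{-1}\varphi_0(r\,\cdot)$ join it, within $\operatorname{Emb}(X,Y)$, to an element of $T^2$ as $r\to0$. Hence $\Lambda$ is contractible.

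*Step 1: potentials.* Choose $a',s'$ and $\varepsilon>0$ with
$$a<a'<s',\qquad s<s'<d,\qquad 2a'+\varepsilon s'<c .$$
Let $\gamma_\tau$ be the piecewise linear path through the four maps
$$(z_1,z_2),\qquad(z_1+z_2,\,z_2),\qquad(z_1+z_2,\,-z_1),\qquad(z_1^2+z_2,\,-z_1).$$
Each $\gamma_\tau$ is a polynomial automorphism of $\mathbb C^2$, and $\gamma_1^{-1}$ satisfies (8). Let $h_\tau$ be the first component of $\gamma_\tau$. The function $z_2$ is nonconstant on every curve $\{h_\tau=0\}$.

For $\rho>0$ put
$$\chi=\varepsilon\log(1+|z_1|^2)+\log(1+|z_2|^2),$$
$$\phi_{\tau,\rho}=a'\log\big(|h_\tau/\rho|^2+e^\chi\big)+(s'-a')\chi .$$
These functions are smooth and strictly plurisubharmonic. For fixed $\rho$ we have, uniformly in $\tau$,
$$\phi_{\tau,\rho}\le(2a'+\varepsilon s')u_1^++s'u_2^++O(1).\tag{9}$$

Put $Q_{\tau,\rho}(w)=\gamma_\tau^{-1}(\rho w_1,w_2)$ and $\chi_\tau(w_2)=\chi(\gamma_\tau^{-1}(0,w_2))$. As $\rho\to0$, the function $\phi_{\tau,\rho}\circ Q_{\tau,\rho}$ converges in $C^\infty_{\rm loc}$, uniformly in $\tau$, to
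$$\phi_\tau=a'\log(|w_1|^2+e^{\chi_\tau})+(s'-a')\chi_\tau .$$

*Step 2: embeddings into the limit.* Put $x_1=a'|w_1|^2/(|w_1|^2+e^{\chi_\tau})\in[0,a')$. Then
$$d^c\phi_\tau=x_1\frac{d\theta_1}{2\pi}+(s'-x_1)\,d^c\chi_\tau .$$
Near $X$, use $x_1=\pi|z_1|^2$, $\theta_1$ and $\zeta=z_2/\sqrt{s'-x_1}$. The standard primitive of $\omega_0$ is then
$$x_1\frac{d\theta_1}{2\pi}+(s'-x_1)\,\upsilon,\qquad \upsilon=d^c(\pi|\zeta|^2).$$
On a neighborhood of $X$ we have $x_1<a'$. Since $s<s'$, the coordinate $\zeta$ there stays in a closed round disk $D$ of area less than $1$.

The area form $dd^c\chi_\tau$ on $\mathbb C$ has total mass at least $1$, because $z_2(\gamma_\tau^{-1}(0,w_2))$ is a nonconstant polynomial. For $\tau=0,1$ the function $\chi_\tau$ is radial. Hence there is a path of area-preserving embeddings $e_\tau:D\to(\mathbb C,dd^c\chi_\tau)$ that are rotation-equivariant for $\tau=0,1$. To obtain it, apply Moser's method on a large round disk, comparing with the constant form of the same mass and taking the primitive from the Neumann problem.

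Write $e_\tau^*d^c\chi_\tau=\upsilon+df_\tau$ with $f_\tau(0)=0$. The map
$$E_\tau:(x_1,\theta_1,\zeta)\mapsto\big(x_1,\ \theta_1+2\pi f_\tau(\zeta),\ w_2=e_\tau(\zeta)\big)$$
is a smooth embedding, also along $x_1=0$. It pulls $d^c\phi_\tau$ back to the standard primitive plus $s'\,df_\tau$. So it embeds a neighborhood of $X$ symplectically in $(\mathbb C^2,dd^c\phi_\tau)$. It is $T^2$-equivariant for $\tau=0,1$.

*Step 3: two Moser corrections.* Near $X$, the form $(Q_{\tau,\rho}\circ E_\tau)^*dd^c\phi_{\tau,\rho}$ differs from $\omega_0$ by the differential of
$$E_\tau^*\,d^c(\phi_{\tau,\rho}\circ Q_{\tau,\rho}-\phi_\tau).$$
This one-form tends to zero with all derivatives as $\rho\to0$. For a fixed small $\rho$, Moser's method therefore gives a path of symplectic embeddings $X\to(\mathbb C^2,dd^c\phi_{\tau,\rho})$.

For the polydisk we may take $\Psi=c\log(1+|z_1|^2)+d\log(1+|z_2|^2)$. By (9), $\Psi-\phi_{\tau,\rho}\to\infty$ at infinity. For large $C$, the function
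$$\widetilde\phi_\tau=\operatorname{rmax}(\phi_{\tau,\rho},\Psi-C)$$
equals $\phi_{\tau,\rho}$ near the image of $X$, and equals $\Psi-C$ outside a compact set.

Apply Moser's method to the linear path of Kähler forms from $dd^c\widetilde\phi_\tau$ to $\omega_Y$, using the compactly supported primitive $d^c(\Psi-\widetilde\phi_\tau)$. This gives the path $\varphi_\tau\in\operatorname{Emb}(X,Y)$.

In both corrections, the forms and primitives are invariant under $T^2$ when $\tau=0$, and under the relevant circle action in (8) when $\tau=1$. Hence $\varphi_0$ is $T^2$-equivariant and $\varphi_1$ satisfies (8). ∎

## References

[Ab] M. Abreu, *Kähler geometry of toric manifolds in symplectic coordinates*, Fields Inst. Commun. 35 (2003).

[ALP] S. Anjos, F. Lalonde, M. Pinsonnault, *The homotopy type of the space of symplectic balls in rational ruled 4-manifolds*, Geom. Topol. 13 (2009).

[Bi] E. Bishop, *Conditions for the analyticity of certain sets*, Michigan Math. J. 11 (1964).

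[CG] D. Cristofaro-Gardiner, *Symplectic embeddings from concave toric domains into convex ones*, J. Differential Geom. 112 (2019).

[Ch] E. M. Chirka, *Complex Analytic Sets*, Kluwer, 1989.

[CM] J. Chaidez, M. Munteanu, *Essential tori in spaces of symplectic embeddings*, Algebr. Geom. Topol. 21 (2021); arXiv:1903.08340.

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*.

[Ev] J. Evans, *Weighted Seshadri constants and ellipsoid embeddings*, arXiv:2605.27574.

[EV] M. Entov, M. Verbitsky, *Unobstructed symplectic packing by ellipsoids for tori and hyperkähler manifolds*, arXiv:1704.00636.

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[HPW] R. Hind, M. Pinsonnault, W. Wu, *Symplectomorphism groups of non-compact manifolds, orbifold balls, and a space of Lagrangians*, J. Symplectic Geom. 14 (2016).

[LP] F. Lalonde, M. Pinsonnault, *The topology of the space of symplectic balls in rational 4-manifolds*, Duke Math. J. 122 (2004).

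[Mc1] D. McDuff, *Symplectomorphism groups and almost complex structures*, in Essays on Geometry and Related Topics, Monogr. Enseign. Math. 38 (2001).

[Mc2] D. McDuff, *Symplectic embeddings of 4-dimensional ellipsoids*, J. Topol. 2 (2009).

[MP] D. McDuff, L. Polterovich, *Symplectic packings and algebraic geometry*, Invent. Math. 115 (1994).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[Mu] M. Munteanu, *Noncontractible loops of symplectic embeddings between convex toric domains*, arXiv:1809.04147.

[WN] D. Witt Nyström, *Canonical growth conditions associated to ample line bundles*, arXiv:1509.05528.
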